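\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\def\bbZ{{\mathbb Z}}\def\bbR{{\mathbb R}}\def\bbP{{\mathbb P}}\def\bbE{{\mathbb E}}
\def\cC{{\cal C}}\def\cH{{\cal H}}\def\cF{{\cal F}}
\def\eps{\varepsilon}\def\LA{\Lambda}\def\one{{\bf 1}}\def\be{{\bf e}}\def\bh{{\bf h}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title{Rapid Mixing of the Swendsen-Wang Algorithm\\ away from the Potts Transition Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For large $q$, the Swendsen-Wang algorithm for the $q$-state Potts model on the $d$-dimensional torus is exponentially slow at the transition point. It is expected to be fast at every other temperature. We prove this for all but finitely many pairs $(d,q)$. There are absolute constants $d_0$ and $q_0$ such that, if $d\ge d_0$ or $q\ge q_0$, the random-cluster measure has exponential weak spatial mixing at \emph{every} temperature other than the transition point. At all these temperatures the Swendsen-Wang algorithm mixes in polynomial time, random-cluster heat bath dynamics mixes in time $O(L^d\log L)$, and the free energy is analytic.
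\end{abstract}

\section{Introduction}

The time a Markov chain needs to equilibrate a lattice spin system reflects the phase diagram of the system. For the Potts model at low temperature, single-spin dynamics gets trapped in one of the $q$ ordered phases, whereas the Swendsen-Wang (SW) algorithm \cite{SW} moves freely among them. On the fast side, SW is known to mix in polynomial time for $q=2$ on every graph \cite{GuJ}, on the square lattice off criticality \cite{U1}, and on tori of any dimension at all high and all sufficiently low temperatures \cite{GS}. On the slow side, first order transitions produce exponential bottlenecks, on the complete graph \cite{GJ} and on the lattice \cite{BCT,GL}. In particular, Borgs, Chayes and Tetali \cite{BCT} showed that for large $q$ the mixing time at the transition point $\beta_0$, on a torus of side $L$, is exponential in $L^{d-1}$.

These results suggest that $\beta_0$ is the only obstacle. In this paper we prove that this is so, with at most finitely many exceptional pairs $(d,q)$.

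Gheissari and Sinclair \cite{GS} reduced the question to a static one, weak spatial mixing of the random-cluster measure. This property is conjectured to hold for all $\beta\ne\beta_0$; see \cite[Section 1.4]{DGR} and \cite{GS,DG}. It is known for $\beta<\beta_0$ \cite{DRT}, for $d=2$ \cite{BD}, for $q=2$ \cite{DGR}, and for large $\beta$ \cite{GS}. The open case is the ordered phase with $d,q\ge3$. There Pirogov-Sinai theory gives detailed information \cite{LMMRS,BCT} and efficient samplers \cite{BCHPT}, but only when $q$ is large in terms of $d$. For fixed $q$ and large $d$, Biskup and Chayes \cite{BC} showed that the magnetization is close to its mean-field value, which does not by itself give decay of correlations. As far as we know, for $q=3$ the conjecture was open in every dimension $d\ge3$.

We now give the definitions needed for our statements. The Potts measure on a finite graph $(V,E)$ gives $\sigma\in\{1,\dots,q\}^V$ a weight $\exp(\beta\sum_{xy\in E}\one\{\sigma_x=\sigma_y\})$. The random-cluster measure gives $\omega\in\{0,1\}^E$ a weight
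\[
(e^\beta-1)^{|\omega|}\,q^{\kappa(\omega)},
\]
where $|\omega|$ counts open edges and $\kappa(\omega)$ counts open clusters. Let $\|\cdot\|$ be the $\ell_\infty$ norm. Let $\LA_n=\{x\in\bbZ^d:\|x\|\le n\}$, with edge set $E_n$ and boundary $\partial\LA_n=\{x:\|x\|=n\}$. We write $\phi^0_n$ and $\phi^1_n$ for the free and wired random-cluster measures on $\LA_n$; in the wired one, all clusters meeting $\partial\LA_n$ count as one. For an edge $e$ at the origin, set
\[
\delta_n=\phi_n^1(\omega_e)-\phi^0_n(\omega_e).
\]
We say that \emph{weak spatial mixing} holds if $\delta_n\le Ce^{-cn}$ for some $c,C>0$. By monotone coupling, any two boundary conditions on $\LA_n$ then give laws on $E_{n/2}$ that are exponentially close in total variation. The transition point $\beta_0=\beta_0(d,q)$ is the threshold for spontaneous magnetization.

\begin{theorem}\label{thm:wsm}
There are absolute constants $d_0$ and $q_0$ with the following property. Let $d,q\ge2$ be integers with $d\ge d_0$ or $q\ge q_0$. Then weak spatial mixing holds for every $\beta\ne\beta_0$.
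\end{theorem}

Let $\tau^{\rm SW}$ and $\tau^{\rm RC}$ be the worst-case total variation mixing times of the SW algorithm and of random-cluster heat bath dynamics on the torus $T_{L,d}=(\bbZ/L\bbZ)^d$.

\begin{theorem}\label{thm:mix}
For $d,q$ as in Theorem~\ref{thm:wsm} and every $\beta\ne\beta_0$,
\[
\tau^{\rm RC}=O(L^d\log L)\qquad\text{and}\qquad\tau^{\rm SW}=O(L^{2d}\log L).
\]
\end{theorem}

\begin{corollary}\label{cor}
For $d,q$ as in Theorem~\ref{thm:wsm}, the infinite-volume random-cluster measure is unique for every $\beta\neq\beta_0$. The free energy and the spontaneous magnetization are analytic on $(\beta_0,\infty)$.
\end{corollary}

So the slowdown found in \cite{BCT} occurs at exactly one temperature. We do not prove the whole conjecture: finitely many pairs remain, among them $d=q=3$, and we do not compute $d_0$ and $q_0$. The SW bound is also not expected to be sharp; the true order should be $\log L$.

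Informally, a mixing failure above $\beta_0$ would signal a second transition inside the ordered phase. We show that the system enters this phase with a magnetization so large that no such transition can follow.

Section~\ref{sec:prelim} collects background and reduces Theorem~\ref{thm:wsm} to two propositions. The first is proved in Section~\ref{sec:ord}. Section~\ref{sec:blocks} prepares the second, which is proved in Section~\ref{sec:wsm}. The main results are deduced in Section~\ref{sec:main}, and a coarse graining estimate is left to the appendix. A reader who wants only the main ideas can go from Section~\ref{sec:strat} to Sections~\ref{sec:swap} and~\ref{sec:contr}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Algorithms}\label{sec:alg}

Let $p=1-e^{-\beta}$. A step of the SW algorithm opens each monochromatic edge independently with probability $p$, and then gives each open cluster an independent uniform color. A step of random-cluster heat bath dynamics resamples a uniformly chosen edge given all the others. We use two known results.

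\begin{itemize}
\item Weak spatial mixing implies $\tau^{\rm RC}=O(L^d\log L)$ \cite[Theorem 1.1]{GS}.
\item The spectral gap of the SW algorithm is at least a constant times that of random-cluster heat bath dynamics \cite{U2}.
\end{itemize}

\subsection{The Random-Cluster Measure}\label{sec:rc}

We will need edge-dependent weights. Let $F$ be a finite set of edges of $\bbZ^d$ and $\bh\in\bbR^F$ a \emph{field}. A boundary condition $\xi$ is a partition of the vertices incident both to $F$ and to its complement. We set
\[
\phi^\xi_{F,\bh}(\omega)\propto\exp\Bigl(\sum_{e\in F}h_e\omega_e\Bigr)q^{\kappa^\xi(\omega)},
\]
where $\kappa^\xi$ counts clusters after each class of $\xi$ is identified. Inverse temperature $\beta$ corresponds to the constant field $h=\log(e^\beta-1)$. The following facts are in \cite[Chapters 3--5]{Gr}.

\begin{itemize}
\item[(P1)] Conditioning on some edges gives a measure of the same form on the others. The conditional probability that an edge is open, given any set of other edges, increases with their states, with $\xi$ and with $\bh$. For bounded fields it is bounded away from $0$ and $1$. The FKG inequality holds.

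\item[(P2)] The limits $\phi_\beta^0$ and $\phi^1_\beta$ are ergodic, invariant under lattice symmetries, and have at most one infinite cluster. They coincide exactly when the increasing function $m(\beta)=\phi^1_\beta(\omega_e)$ is continuous at $\beta$. We then call $\beta$ \emph{regular}. At regular $\beta$, probabilities of local events converge uniformly in the boundary condition.

\item[(P3)] Sample $\phi^1_\beta$, give the infinite cluster color $1$, and color the finite clusters independently and uniformly. This gives an ergodic Potts Gibbs state $\mu_\beta$. Given the colors, the monochromatic edges are open independently with probability $p$. The probability $\theta$ that the origin is in the infinite cluster is positive for $\beta>\beta_0$.
\end{itemize}

Let $G_\beta(e,f)\ge0$ be the covariance of $\omega_e$ and $\omega_f$ under $\phi^1_\beta$. Distances between edges are measured between midpoints.

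An \emph{exploration} is defined from independent uniform variables $U_1,U_2,\dots$ on $[0,1]$. Let $\cF_t=\sigma(U_1,\dots,U_t)$. At step $t$ the exploration reveals a new edge $e_t$, chosen in an $\cF_{t-1}$-measurable way. It \emph{drives} a sample of a measure as follows: $e_t$ is open if $U_t$ is at most its conditional probability of being open, given the earlier values of that sample. A measure living on fewer edges ignores the other steps. One exploration can drive several samples, and each has the correct law. If the measures are ordered as in (P1), so are the samples.

\subsection{Proof Strategy}\label{sec:strat}

From now on $d,q\ge3$ and $\beta>\beta_0$. The first step controls the infinite-volume state.

\begin{proposition}\label{prop:ord}
There are absolute constants $d_0,q_0$ such that, if $d\ge d_0$ or $q\ge q_0$, then every $\beta>\beta_0$ is regular and
\[
G_\beta(e,f)\le C\exp(-c\|e-f\|^{1/4}),
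\]
where $c,C>0$ depend only on $d$ and $q$.
\end{proposition}

To prove it we take two independent ordered configurations and swap them on clusters of an auxiliary percolation. The decay follows if this percolation is subcritical. Gaussian domination shows that along any sufficiently spread out collection of paths, spins are nearly as predictable as in mean-field theory. In the worst case, $q=3$ at the transition point, the resulting branching ratio is $\frac{17}{12}\log2\approx0.982$.

Proposition~\ref{prop:ord} says nothing about boundary conditions, and a free boundary favors the wrong phase. The second step removes this difficulty for all $d,q\ge3$.

\begin{proposition}\label{prop:crit}
Let $\beta>\beta_0$ be regular. Suppose that
\[
\sum_{f:\|f-e\|>r}G_{\beta'}(e,f)\to0\qquad\text{as }r\to\infty,
\]
uniformly for $\beta'$ near $\beta$. Then weak spatial mixing holds at $\beta$.
\end{proposition}

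Here we show that, far from the boundary, the free and wired samples lie between infinite-volume samples at nearby temperatures. A decision tree inequality then shows that an exploration rarely finds a disagreement between these outer samples. An exploration that follows the disagreements of the free and wired samples must therefore die out.

\section{The Ordered Phase}\label{sec:ord}

In this section $c$ and $C$ are absolute constants unless stated otherwise, and $b=2d\beta$. We write $s_x=\be_{\sigma_x}\in\bbR^q$, where $\be_1,\dots,\be_q$ is the standard basis, and
\[
\nu=\mu_\beta(s_x)=\theta\be_1+(1-\theta)\one/q .
\]
Let $D$ be the transition operator of simple random walk, and $g=\sum_{k\ge0}D^k$.

\subsection{Gaussian Domination}

\begin{lemma}\label{lem:gd}
If $\beta$ is regular and $f:\bbZ^d\to\bbR^q$ has finite support, then
\[
\mu_\beta\bigl(e^{\langle f,s-\nu\rangle}\bigr)\le q\,e^{\langle f,gf\rangle/2b}.
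\]
\end{lemma}

\begin{proof}
First let $\sum_xf_x=0$. The Potts weight is proportional to $\exp(-\frac\beta2\sum_{xy}|s_x-s_y|^2)$. On a torus of even side, Gaussian domination \cite{FSS} (see also \cite[Chapter 10]{FV}) therefore bounds the mean of $e^{\langle f,s\rangle}$ by $\exp(\langle f,(1-D)^{-1}f\rangle/2b)$. As the torus grows, the quadratic form converges to $\langle f,gf\rangle$.

By (P2), the partition of a fixed finite set into clusters converges in law to that under $\phi^1_\beta$. So the Potts measures on the tori converge to the average of the $q$ color rotations of $\mu_\beta$. This gives the claim.

For general $f$, let $f^R$ be $f$ minus the average of its translates over $\LA_R$. By the ergodic theorem, the bounded variables $\langle f^R,s-\nu\rangle$ converge to $\langle f,s-\nu\rangle$. By dominated convergence in Fourier space, $\langle f^R,gf^R\rangle\to\langle f,gf\rangle$.
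\end{proof}

\subsection{Skeletons}

Lemma~\ref{lem:gd} is weak on dense sets, so we extract a sparse part from each long path. The binary construction is of the kind used for random interlacements; see \cite{Rath}.

Let $n=d^2$ and $L_j=10^jd^4$. A $0$-pattern rooted at $z$ is the set $\{z\}$. A $j$-pattern rooted at $z$ is the union of two $(j-1)$-patterns, one rooted at $z$ and the other at some $z'$ with $\|z'-z\|=L_j$. A \emph{$j$-skeleton} consists of a $j$-pattern rooted at the origin, together with a self-avoiding path of $n$ vertices starting at each of its $2^j$ points.

Every self-avoiding path from the origin to $\partial\LA_{2L_j}$ contains a $j$-skeleton, because each of its vertices is at distance at least $L_j$ from one of its ends. The number $N_j$ of patterns with a given root satisfies $N_j\le(3L_j)^dN_{j-1}^2$. Hence the number of $j$-skeletons is at most
\begin{equation}\label{count}
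\bigl[e^{Cd\log d}(2d)^{n-1}\bigr]^{2^j}.
\end{equation}
For a vertex set $A$, let $e(A)$ be the number of edges with both ends in $A$.

\begin{lemma}\label{lem:sparse}
Let $A$ be the vertex set of a skeleton, or a single vertex. With $\eta_d=Cd^{-1/2}\log d$,
\[
e(A)\le2|A|\log d,\qquad\langle\one_A,g\one_A\rangle\le C|A|,\qquad\langle D\one_A,gD\one_A\rangle\le\eta_d|A|.
\]
\end{lemma}

\begin{proof}
An $i$-pattern lies within $\frac{10}9L_i$ of its root. So if two paths start in different halves of an $i$-pattern, their neighborhoods are at distance at least $L_i/2$. Each path has $2^{i-1}$ such partners. Projecting the walk on three coordinates gives $g(x,y)\le Cd/\|x-y\|$. Pairs of distinct paths therefore contribute nothing to $e(A)$, and at most
\[
|A|\sum_{i\ge1}2^in\,Cd/L_i\le C|A|/d
\]
to each quadratic form. It remains to treat one set $P$ with $|P|\le d^2$.

The isoperimetric inequality gives $e(S)\le d|S|(1-|S|^{-1/d})\le|S|\log|S|$ for every finite $S$. This proves the first bound.

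Let $N(y)$ be the number of neighbors of $y$ in $P$, and $B=\{y:N(y)\ge\sqrt d\}$. Since $\sum_yN(y)=2d|P|$, we have $|B|\le2\sqrt d|P|$. Hence $\sum_{y\in B}N(y)\le2e(P\cup B)\le C\sqrt d|P|\log d$. Splitting $\sum_yN(y)^2$ according to $B$ gives
\[
\langle D\one_P,D\one_P\rangle\le C|P|d^{-1/2}\log d .
\]
This quantity bounds $\langle\one_P,D^k\one_P\rangle$ for $2\le k\le5$. The terms with $k\ge6$ sum to at most $2|P|^2\sum_{k\ge3}D^{2k}(0,0)$, and the last sum is at most $Cd^{-3}$ by a standard estimate \cite[Chapter 5]{HH}. This proves the third bound. The second follows from $g=1+D+DgD$.
\end{proof}

If the origin is in the infinite cluster, then for every $j$ some $j$-skeleton is open and has color $1$. Since $p\le\beta$, (P3) and \eqref{count} give
\begin{equation}\label{theta}
\theta\le\bigl[e^{Cd\log d}\,b^{n-1}\bigr]^{2^j}\max_A\mu_\beta(\sigma\equiv1\text{ on }A),
\end{equation}
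where the maximum is over vertex sets of $j$-skeletons.

\subsection{Spins on a Skeleton}

We treat large $b$ first.

\begin{lemma}\label{lem:large}
There are absolute constants $b_1$ and $c>0$ such that, if $\beta>\beta_0$ is regular and $b\ge b_1$, then for every skeleton
\[
\mu_\beta\bigl(\sigma_x\ne1\text{ for at least half of the }x\in A\bigr)\le qe^{-cb|A|}.
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:gd} and~\ref{lem:sparse} and Chernoff's bound, the fraction of vertices of $A$ with color $1$ is at least $\nu_1+\frac14$ with probability at most $qe^{-cb|A|}$. The same holds for a fraction at most $\nu_1-\frac14$. Since $n=d^2$, we can choose $b_1$ so that
\begin{equation}\label{b1}
e^{Cd\log d}(2b)^ne^{-cbn}\le e^{-1}\qquad\text{for all }d\ge3,\ b\ge b_1 .
\end{equation}
If $\nu_1\le\frac34$, then \eqref{theta} gives $\theta\le qe^{-2^j}$ for all $j$, contradicting $\beta>\beta_0$. So $\nu_1>\frac34$, and the claim follows.
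\end{proof}

Given the other spins, a spin equals $1$ with probability at most $e^b/q$. Counting open paths of color $1$ shows that $\theta>0$ requires both $b\ge1$ and $be^b\ge q$. We fix an integer $q_0>b_1e^{b_1}$. For $q\ge q_0$, every $\beta>\beta_0$ then has $b>b_1$.

For the finitely many remaining $q$ we use mean-field theory. On probability vectors $y\in\bbR^q$, let
\[
\Phi_b(y)=-\sum_ay_a\log y_a+\frac b2|y|^2,\qquad b_q=\frac{2(q-1)}{q-2}\log(q-1).
\]
The maximizers of $\Phi_b$ are known \cite{EW}. They are the uniform vector if $b\le b_q$, and the permutations of a vector $w(b)=(w_1,w_2,\dots,w_2)$ if $b\ge b_q$. The vector $w(b)$ is continuous in $b$, and $w_1/w_2\ge(q-1)^2$. Every maximizer satisfies $y_a\propto e^{by_a}$. We will use that
\begin{equation}\label{elem}
\frac{\sqrt u\,\log u}{u-1}\le\frac43\log2<1\qquad\text{for }u\ge4,
\end{equation}
the left side being decreasing. Taking $u=(q-1)^2$ shows that $b_q<q$.

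\begin{lemma}\label{lem:mf}
Fix $q\ge3$ and $\eps>0$, and let $d$ be large enough. Let $\beta>\beta_0$ be regular with $b\le2b_1$, and put $w=w(\max\{b,b_q\})$. Then for every skeleton and every coloring $\tau$ of its vertex set $A$,
\[
\mu_\beta(\sigma=\tau\text{ on }A)\le e^{\eps|A|}\prod_{x\in A}w_{\tau_x}.
\]
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to $d\to\infty$, uniformly in $A$ and in $b\in[1,2b_1]$. Let $A$ be as in Lemma~\ref{lem:sparse}. For $x\in A$, put
\[
W_x=\max_a\Bigl|\frac1{2d}\sum_{y\sim x,\ y\notin A}\bigl(\one\{\sigma_y=a\}-\nu_a\bigr)\Bigr| .
\]
Choose a color and a sign for each $x$. This bounds $e^{t\sum_xW_x}$ by a sum of $(2q)^{|A|}$ terms $e^{\langle f,s-\nu\rangle}$, each with $|f_y|\le tD\one_A(y)$. With $t=\eta_d^{-1/2}$, Lemmas~\ref{lem:gd} and~\ref{lem:sparse} give $\mu_\beta(e^{t\sum_xW_x})\le(4q^2)^{|A|}$. By Jensen's inequality,
\begin{equation}\label{W}
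\mu_\beta\bigl(e^{2b\sum_xW_x}\bigr)\le e^{o(1)|A|}.
\end{equation}

Given the spins outside $A$, the logarithm of the weight of $\tau$ differs from $b\sum_x\nu_{\tau_x}$ by at most $3\beta e(A)+b\sum_xW_x$. Let $\pi$ be the probability vector with $\pi_a\propto e^{b\nu_a}$. Since $\beta e(A)=o(1)|A|$, we conclude from \eqref{W} that
\begin{equation}\label{pi}
\mu_\beta(\sigma=\tau\text{ on }A)\le e^{o(1)|A|}\prod_{x\in A}\pi_{\tau_x}.
\end{equation}

We locate $\nu$ by the method of \cite{BC}. By the variational principle \cite[Chapter 6]{FV}, the pressure is at least $\max\Phi_b$, and it equals the entropy density of $\mu_\beta$ plus $\frac b2\mu_\beta(\sigma_x=\sigma_y)$ for an edge $xy$. The entropy density is at most the entropy of $\nu$. Taking $A=\{0\}$ in \eqref{W}, we also get
\[
\mu_\beta(\sigma_x=\sigma_y)\le|\nu|^2+\mu_\beta(W_0)=|\nu|^2+o(1).
\]
Thus $\Phi_b(\nu)\ge\max\Phi_b-o(1)$.

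Suppose the lemma fails along a sequence $d\to\infty$. Pass to a subsequence along which $b\to b'$ and $\nu$ converges. The limit of $\nu$ maximizes $\Phi_{b'}$, so $\pi$ has the same limit. Its largest coordinate is the first. If the limit is $w(b')$, then \eqref{pi} gives the asserted bound for large $d$, a contradiction. Otherwise the limit is uniform and $b'\le b_q$, so $b\pi_1\to b'/q<1$. Then \eqref{theta} and \eqref{pi} give $\theta=0$ for large $d$, again a contradiction.
\end{proof}

\subsection{Cluster Swapping}\label{sec:swap}

The following two-replica construction goes back to \cite{vdB,CMR,She}. Let $\sigma,\sigma'$ be independent samples from Gibbs states $\mu,\mu'$ at the same $\beta$. Put $u_x=s_x-s'_x$ and $v_x=s_x+s_x'$. Given the spins, declare each edge $xy$ \emph{active} independently with probability
\[
1-e^{-\beta(u_x\cdot u_y)_+}\le\beta(u_x\cdot u_y)_+ .
\]
The two Gibbs factors of $xy$ multiply to $\exp(\frac\beta2(v_x\cdot v_y+u_x\cdot u_y))$. So an inactive edge has joint weight $\exp(\frac\beta2(v_x\cdot v_y-|u_x\cdot u_y|))$, which is unchanged if $\sigma$ and $\sigma'$ are exchanged at one endpoint. The weight of any edge is unchanged by an exchange at both endpoints.

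Let $S$ be finite and let $K$ be the union of the active clusters meeting $S$. By the Gibbs property in large boxes, exchanging $\sigma$ and $\sigma'$ on $K$, whenever $K$ is finite, preserves the joint law. Let $F$ and $F'$ be $[0,1]$-valued functions of the spins in finite sets $S$ and $S'$. The exchange reverses the sign of $F(\sigma)-F(\sigma')$. If there are no infinite active clusters, it follows that $\mu(F)=\mu'(F)$, so $\mu=\mu'$. It also follows that
\begin{equation}\label{swapcov}
|{\rm Cov}_\mu(F,F')|=\bigl|\bbE[(F(\sigma)-F(\sigma'))F'(\sigma)]\bigr|\le\bbP(K\cap S'\ne\emptyset).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:ord}]
Fix $\beta>\beta_0$. Let $\mu$ and $\mu'$ be any two limits of states $\mu_{\beta'}$, with $\beta'\to\beta$ through regular values. They are translation invariant Gibbs states at $\beta$. We claim that
\begin{equation}\label{active}
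\bbP(\text{an active path joins $0$ to }\partial\LA_{2L_j})\le2qe^{-2^j}.
\end{equation}

Suppose first that $b>b_1$, so that both states obey the bound of Lemma~\ref{lem:large}. On an active skeleton, $\sigma_x\ne\sigma'_x$ at every vertex. So one of the two samples differs from $1$ on at least half of $A$. Since $u_x\cdot u_y\le2$, a given skeleton is active with probability at most $(2\beta)^{(n-1)2^j}\,2qe^{-cb|A|}$. Now \eqref{count} and \eqref{b1} give \eqref{active}.

Suppose next that $b\le b_1$. Then $q<q_0$, and we may take $d$ large. Both states obey the bound of Lemma~\ref{lem:mf}, with the same $w=w(b^*)$, where $b^*=\max\{b,b_q\}$. If $(\sigma_x,\sigma_x')=(a,c)$ and $(\sigma_y,\sigma'_y)=(a',c')$, with $a\ne c$ and $a'\ne c'$, then
\[
(u_x\cdot u_y)_+=\one\{a=a'\}+\one\{c=c'\}.
\]
We therefore consider the following matrix, indexed by ordered pairs of distinct colors:
\[
M\bigl((a,c),(a',c')\bigr)=\bigl(\one\{a=a'\}+\one\{c=c'\}\bigr)w_{a'}w_{c'} .
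\]
Let $\psi(a,c)=1$ if $1\in\{a,c\}$, and $\psi(a,c)=\frac34$ otherwise. In these two cases $M\psi/\psi$ equals, respectively,
\[
qw_1w_2+\tfrac34(q-2)w_2^2\qquad\text{and}\qquad\tfrac83w_1w_2+2(q-2)w_2^2 .
\]
Put $u=w_1/w_2\ge(q-1)^2$. Both expressions are then at most $\frac{17}{16}qw_1w_2$. We have $\log u=b^*(w_1-w_2)$ and $w_2=1/(u+q-1)$. Using $q\le1+\sqrt u$ and \eqref{elem},
\[
b^*qw_1w_2=\frac{u\log u}{u-1}\cdot\frac q{u+q-1}\le\frac{\sqrt u\log u}{u-1}\le\frac43\log2 .
\]
Hence $bM\psi\le\lambda\psi$, where $\lambda=\frac{17}{12}\log2<1$. Summing over the colors along each path, we find that a given skeleton is active with probability at most
\[
\Bigl[\tfrac43\,e^{2\eps n}(\lambda/2d)^{n-1}\Bigr]^{2^j}.
\]
Fix $\eps$ with $e^{2\eps}\lambda<1$. Since $n=d^2$, \eqref{count} gives \eqref{active} for all large $d$. Only finitely many $q$ are involved, so one $d_0$ serves for all of them.

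By \eqref{active} there are no infinite active clusters, and so $\mu=\mu'$. For an edge $xy$ we have $m(\beta')=(1-e^{-\beta'})\mu_{\beta'}(\sigma_x=\sigma_y)$. Taking limits from the left and from the right shows that $m$ is continuous at $\beta$. Thus $\beta$ is regular, and we may take $\mu=\mu'=\mu_\beta$.

For $e\ne f$, (P3) shows that $G_\beta(e,f)$ is $p^2$ times the covariance of the events that $e$ and $f$ are monochromatic. The decay now follows from \eqref{swapcov} and \eqref{active}, because $\log2/\log10>1/4$.
\end{proof}

\section{Blocks and Annuli}\label{sec:blocks}

We now fix $d,q\ge3$ and $\beta>\beta_0$, with constant field $h$. Constants may depend on these parameters.

\subsection{Good Blocks}

Fix an integer $\ell$. A \emph{block} is a point $x\in\bbZ^d$. It has a \emph{cell} $\ell x+[0,\ell)^d$ and a box $Q_x=\ell x+\LA_{2\ell}$. Blocks $x$ and $y$ are adjacent if $\|x-y\|=1$.

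The block $x$ is \emph{good} if the restriction of $\omega$ to $Q_x$ has exactly one cluster of diameter at least $\ell$, called its \emph{giant}, and $\ell x+\LA_\ell$ contains an open path of diameter at least $\ell$. Otherwise it is \emph{bad}. The giants of adjacent good blocks intersect. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:good}
As $\ell\to\infty$, the probability that block $0$ is good tends to $1$, uniformly in the boundary condition on $\LA_{4\ell}$.
\end{lemma}

Fix a large $\ell$. By continuity, the probability of being bad stays small for all fields with values in some bounded open interval $I\ni h$. Say that $x$ is \emph{inside} $F$ if $F$ contains all edges of $\ell x+\LA_{4\ell}$. Among any $k$ blocks, at least $k/9^d$ have disjoint boxes of this size. So (P1) and a count of connected sets give the following estimate, for all boundary conditions on $F$ and all fields with values in $I$.

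\begin{itemize}
\item[(B)] A given block lies in a connected set of at least $k$ blocks inside $F$, at least half of them bad, with probability at most $e^{-k}$.
\end{itemize}

Let $\cC$ be a connected set of blocks with finite complement. Let $\cH$ be a component of the complement, and $\partial\cH$ the set of its blocks adjacent to $\cC$. Then $\partial\cH$ is connected \cite{Tim}. If all its blocks are good, we obtain:

\begin{itemize}
\item[(L)] The giants of $\partial\cH$ are connected to each other within $\bigcup_{x\in\partial\cH}Q_x$. An open path from the cell of $x\in\partial\cH$ to the boundary of $Q_x$ meets the giant of $x$.
\end{itemize}

For $1\le u<v$, the \emph{annulus} $A(u,v)$ is $E_v\setminus E_u$, and its width is $v-u$. For a configuration $\zeta$ on $A(u,v)$, let $\chi(\zeta)$ be the number of its clusters meeting both $\partial\LA_u$ and $\partial\LA_v$.

\begin{lemma}\label{lem:cross}
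For all boundary conditions on $A(u,v)$ and all fields with values in $I$, the probability that $\chi\ge2$ is at most $Cv^de^{-c(v-u)}$.
\end{lemma}

\begin{proof}
Let $\cC$ consist of the blocks that are not inside $E_v$, and of those joined to them by paths of bad blocks inside $A(u,v)$. By (B), outside an event of the stated probability, $\ell x$ is at distance more than $6\ell$ from $\LA_u$ for all $x\in\cC$. Let $\cH$ be the component of the complement containing the origin. The blocks of $\partial\cH$ are then inside $A(u,v)$ and good. Every crossing path visits one of their cells, so $\chi\le1$ by (L).
\end{proof}

\subsection{The Free Energy of an Annulus}

Let $A=A(u,v)$ carry a bounded field. For $i,j\in\{0,1\}$, let $Z^{ij}$ be the total weight of the configurations in a large box that equal $i$ on $E_u$ and $j$ outside $E_v$. Let $\phi^{ij}$ be the corresponding measure on $A$. Put
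\[
T(A)=\log\frac{Z^{11}Z^{00}}{Z^{10}Z^{01}},\qquad\delta^A(e)=\phi^{11}(\omega_e)-\phi^{00}(\omega_e).
\]
These quantities depend only on the field on $A$, and $T(A)\le Cv^{d-1}$. Such surface tensions are used for the random field Ising model in \cite{AHP}, from which we take the idea of part (iii) below. The next lemma does not rely on Lemma~\ref{lem:good}.

\begin{lemma}\label{lem:T}
(i) For any nonempty event $B$ depending on $E_u$, the ratio $\phi_v^1(B)/\phi^0_v(B)$ lies in $[e^{-T(A)},e^{T(A)}]$.

(ii) For any annulus $S\subset A$,
\[
T(A)\le C\sum_{e\in S}\delta^A(e)+C\phi^{00}\bigl((\chi(\omega|_S)-1)_+\bigr).
\]

(iii) Let $A$ be split into consecutive annuli $A_1,S,A_2$, and let the field on $S$ be a constant $t$. Then
\[
\int_\bbR\sum_{e\in S}\delta^A(e)\,dt\le T(A_1)+T(A_2).
\]
\end{lemma}

\begin{proof}
(i) By (P1), the density of $\phi_v^1$ with respect to $\phi^0_v$ on $E_u$ is increasing. The ratio of its extreme values is $e^{T(A)}$.

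For the other parts, fix $\zeta$ on $S$ and contract its clusters. The edges inside $S$ and the edges outside $S$ then form two graphs with $\chi(\zeta)$ common vertices. The rank of a union of subgraphs, one from each, is the sum of their ranks minus an integer between $0$ and $(\chi(\zeta)-1)_+$. Let $Z^{ij}(\zeta)$ be the contribution of $\zeta$ to $Z^{ij}$. It follows that
\begin{equation}\label{glue}
X^i(\zeta)Y^j(\zeta)\le Z^{ij}(\zeta)\le q^{(\chi(\zeta)-1)_+}X^i(\zeta)Y^j(\zeta),
\end{equation}
where $X^i$ and $Y^j$ are suitably normalized partition functions of the inner and outer parts.

(ii) By \eqref{glue},
\[
e^{T(A)}\phi^{11}(\zeta)\phi^{00}(\zeta)\le q^{2(\chi(\zeta)-1)_+}\phi^{10}(\zeta)\phi^{01}(\zeta).
\]
Take logarithms and average under $\phi^{00}$. Relative entropies are nonnegative, so it suffices to bound the relative entropy $H$ of $\phi^{00}$ with respect to $\phi^{11}$ on $S$. Order the edges of $S$. Let $a_e\le a'_e$ be the conditional probabilities that $e$ is open, given the earlier edges, under $\phi^{00}$ and $\phi^{11}$. The chain rule and (P1) give
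\[
H\le C\sum_{e}\phi^{00}(a'_e-a_e)\le C\sum_e\bigl(\phi^{11}(a'_e)-\phi^{00}(a_e)\bigr)=C\sum_e\delta^A(e).
\]

(iii) The integrand is the derivative of $\log(Z^{11}/Z^{00})$. The quotient $Z^{11}/Z^{00}$ is a weighted average of the numbers $Z^{11}(\zeta)/Z^{00}(\zeta)$. These do not depend on $t$, and they increase with $\zeta$. So the integral is at most the logarithm of the ratio of their values at $\zeta\equiv1$ and $\zeta\equiv0$. For these two configurations \eqref{glue} is an equality, and that logarithm equals $T(A_1)+T(A_2)$.
\end{proof}

An arbitrarily small change of the field now makes the boundary irrelevant. This is a version of the rounding effect of \cite{AW}.

\begin{lemma}\label{lem:field}
Let $J\subset I$ be an interval of positive length, and let $k\ge1$ be an integer. For all large $R$ there is a field ${\bf a}\in J^{E_R}$ such that, for the edges $e$ at the origin,
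\[
\phi^1_{E_R,{\bf a}}(\omega_e)-\phi^0_{E_R,{\bf a}}(\omega_e)\le R^{-k}.
\]
\end{lemma}

\begin{proof}
Let $K=2(d+k+1)$, $w=\lfloor R/2^{K+2}\rfloor$ and $w_i=(2^{i+1}-1)w$. We show by induction on $i\le K$ that every annulus of width $w_i$ in $E_R$ carries a field with values in $J$ for which $T\le R^{d-i/2}$. For $i=0$ any field will do.

Split an annulus $A$ of width $w_{i+1}$ into annuli of widths $w_i,w,w_i$. On the first and last, use the fields given by induction. By Lemma~\ref{lem:T}(iii), some constant field $t\in J$ on the middle annulus makes the sum of $\delta^A(e)$ over it at most $2R^{d-i/2}/|J|$. Among disjoint subannuli of width $\lceil\log^2R\rceil$ in the middle annulus, take the one with the smallest sum. Lemmas~\ref{lem:T}(ii) and~\ref{lem:cross} give
\[
T(A)\le\frac{C\log^2R}{|J|\,w}R^{d-i/2}+CR^{2d}e^{-c\log^2R}\le R^{d-(i+1)/2}
\]
for large $R$. This completes the induction.

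Apply the result to $A(1,1+w_K)$, use Lemma~\ref{lem:T}(i), and extend the field arbitrarily. By (P1), enlarging the box only reduces the difference between the wired and free measures.
\end{proof}

\section{Weak Spatial Mixing}\label{sec:wsm}

\subsection{Two Lemmas on Explorations}

The first lemma is a form of the OSSS inequality \cite{OSSS} for monotonic measures, due to Duminil-Copin, Raoufi and Tassion \cite{DRT}; see \cite{Hut} for a two-function version. Our explorations depend on more than one sample, so we repeat their argument.

\begin{lemma}\label{lem:osss}
Let $\psi$ be a measure on a finite set of edges whose conditional probabilities are increasing, as in (P1). Let a sample of $\psi$ be driven by an exploration, and let $\tau$ be a stopping time. Then
\[
\bbE\bigl|\psi(\omega_e\mid\cF_\tau)-\psi(\omega_e)\bigr|\le2\sum_f\bbP(f\text{ is revealed by time }\tau)\,{\rm Cov}_\psi(\omega_e,\omega_f).
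\]
\end{lemma}

\begin{proof}
We may assume that after time $\tau$ the remaining edges are revealed in a fixed order. Let $(V_s)$ be an independent copy of $U=(U_s)$. Let $Y^t$ be the sample obtained with the order of edges determined by $U$, but with $V_s$ in place of $U_s$ for $s\le t$ and for $s>\tau$. Given $\cF_t$, the sample $Y^t$ has law $\psi$. Also $\bbE(Y^0_e\mid U)=\psi(\omega_e\mid\cF_\tau)$ and $\bbE(Y^\tau_e\mid U)=\psi(\omega_e)$. So the left side is at most $\sum_t\bbE(|Y^t_e-Y^{t-1}_e|;\,t\le\tau)$.

Condition on $\cF_{t-1}$, with $t\le\tau$ and $e_t=f$. The samples $Y^t$ and $Y^{t-1}$ use the same variables except at step $t$. They are therefore ordered, and
\[
|Y^t_e-Y^{t-1}_e|=(Y^t_e-Y^{t-1}_e)(Y^t_f-Y^{t-1}_f).
\]
The two diagonal terms have mean $\psi(\omega_e\omega_f)$. Given $U$, all factors are decreasing in $V$, so Harris' inequality applies to the two cross terms. Now $\bbE(Y^t_f\mid U)=\psi(\omega_f)$. Moreover $\bbE(Y_f^{t-1}\mid U)$ is $\cF_t$-measurable, while $\bbE(Y^t_e\mid\cF_t)=\psi(\omega_e)$. Hence each cross term has mean at least $\psi(\omega_e)\psi(\omega_f)$. Summing over $t$ and $f$ proves the lemma.
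\end{proof}

Next we define an exploration of $E_N$ in the spirit of \cite{vdBM,DGR}. It drives samples $\omega^0\le\omega^1$ of $\phi^0_N$ and $\phi^1_N$.

Start with the set $\cC$ of blocks that are not inside $E_N$. Reveal all edges of $E_N$ in the boxes $Q_x$ with $x$ in $\cC$ or adjacent to $\cC$. Add to $\cC$ each adjacent block that is bad in $\omega^0$, or whose box contains an edge where $\omega^0\ne\omega^1$. Repeat until $\cC$ stops growing, and call this time $\tau$. Then reveal the remaining edges in a fixed order. Put
\[
\delta(e)=\bbP(\omega^1_e\ne\omega^0_e)=\phi^1_N(\omega_e)-\phi^0_N(\omega_e),\qquad\rho(e)=\bbP(e\text{ is revealed by time }\tau).
\]

\begin{lemma}\label{lem:expl}
(i) The two samples agree on all edges revealed after time $\tau$.

(ii) There is a constant $C_0$, depending only on $d$ and $\ell$, such that for large $R$ and $j+R\le N/2$,
\[
\sum_{f\in E_j}\rho(f)\le C_0\sum_{e\in E_{j+R}}\delta(e)+CN^{2d}e^{-cR}.
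\]
\end{lemma}

\begin{proof}
(i) At time $\tau$, give the unrevealed edges the same arbitrary values in both samples. Let $e=uv$ be unrevealed. We show that if $u$ and $v$ are connected off $e$ in $\omega^1$, with all edges outside $E_N$ open, then they are connected off $e$ in $\omega^0$. The two conditional laws then have the same single-edge conditional probabilities, and so they coincide.

The cells of $u$ and $v$ belong to $\cH\setminus\partial\cH$ for one component $\cH$ of the complement of $\cC$. We first check that the samples agree on every edge $f$ with an endpoint in the cell of some $y\in\cH$. This is clear unless $f$ lies in $Q_x$ for some $x\in\cC$. In that case take a coordinatewise monotone path of blocks from $y$ to $x$. It contains some $z\in\partial\cH$, and $f$ l?ies in $Q_x\cap Q_y\subset Q_z$, where the samples agree.

So a connecting path that stays in the cells of $\cH$ is open in $\omega^0$. Any other path visits a cell of $\partial\cH$. Its segments before the first and after the last such visit are open in $\omega^0$. Since $e$ is unrevealed, $u$ and $v$ are not interior to any $Q_x$ with $x\in\partial\cH$. By (L), the two segments are connected in $\omega^0$ through revealed edges.

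(ii) Each revealed edge of $E_j$ is within distance $3\ell$ of $\ell y$ for some $y\in\cC$. Consider the components of $\{y\in\cC:Q_y\subset\LA_{j+R}\}$ that contain such a $y$. Since $\cC$ is connected and infinite, each has at least $R/2\ell$ blocks, all inside $E_N$. By (B), except with probability $CN^de^{-cR}$, at least half of the blocks in each such component are good in $\omega^0$. The box of each good block contains a disagreement, and an edge lies in at most $5^d$ boxes. The bound follows.
\end{proof}

\subsection{The Contraction Estimate}\label{sec:contr}

\begin{lemma}\label{lem:poly}
Under the assumptions of Proposition~\ref{prop:crit}, $\delta_N$ decays faster than any power of $N$.
\end{lemma}

\begin{proof}
For an integer $r$ and $\beta_-<\beta<\beta_+$, define the symmetric kernel
\[
K(e,f)=\begin{cases}m(\beta_+)-m(\beta_-)&\text{if }\|e-f\|\le r,\\ 2G_{\beta_+}(e,f)+2G_{\beta_-}(e,f)&\text{otherwise.}\end{cases}
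\]
Choose $r$ large, and then $\beta_\pm$ close to $\beta$. By our assumptions we can arrange that $\sum_eK(e,f)\le1/(2C_0)$, and that the corresponding fields $h_\pm$ lie in $I$.

Fix $k$, let $N$ be large, and put $R=\lfloor\sqrt N\rfloor$. Let $e\in E_{N/2}$, and let $B$ be the edge set of the box of radius $R$ centered at an endpoint of $e$. We claim that
\begin{equation}\label{linear}
\delta(e)\le2R^{-k}+\sum_{f\in B}K(e,f)\rho(f).
\end{equation}

Let the exploration of Lemma~\ref{lem:expl} also drive samples $\omega^-\le\omega^+$ of the restrictions of $\phi^1_{\beta_-}$ and $\phi^1_{\beta_+}$ to $B$. These restrictions inherit the monotonicity in (P1). Take the field on $B$ given by Lemma~\ref{lem:field} with $J=[h,h_+]$, and drive samples $\alpha^0\le\alpha^1$ of its free and wired measures as well. By (P1), $\omega^1\le\alpha^1$ and $\alpha^0\le\omega^+$ on $B$. Hence
\[
\bbP(\omega^1_e>\omega^+_e)\le\bbP(\alpha^1_e>\alpha^0_e)\le R^{-k}.
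\]
In the same way, with $J=[h_-,h]$, we get $\bbP(\omega^0_e<\omega^-_e)\le R^{-k}$.

Let $\tau'$ be the last step before an edge within distance $r$ of $e$ is revealed, or $\tau$ if that comes earlier. This is a stopping time, and $H=\{\tau'<\tau\}$ belongs to $\cF_{\tau'}$. By Lemma~\ref{lem:expl}(i), a disagreement at $e$ implies $H$. Therefore
\begin{align*}
\delta(e)-2R^{-k}&\le\bbP(H,\ \omega^+_e>\omega^-_e)=\bbE\bigl[\one_H\,\bbE(\omega^+_e-\omega^-_e\mid\cF_{\tau'})\bigr]\\
&\le\bigl(m(\beta_+)-m(\beta_-)\bigr)\bbP(H)+\sum_\pm\bbE\bigl|\bbE(\omega^\pm_e\mid\cF_{\tau'})-m(\beta_\pm)\bigr| .
\end{align*}
We have $\bbP(H)\le\sum_{\|f-e\|\le r}\rho(f)$. The edges revealed by time $\tau'$ are at distance more than $r$ from $e$. So Lemma~\ref{lem:osss} gives \eqref{linear}.

Let $S_j=\sum_{e\in E_j}\delta(e)$. Sum \eqref{linear} over $E_j$ and apply Lemma~\ref{lem:expl}(ii). For $j+2R\le N/2$ this gives
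\[
S_j\le CN^dR^{-k}+\tfrac12S_{j+2R}.
\]
Iterating from $j=1$, we obtain $\delta_N\le S_1\le CN^d(R^{-k}+2^{-c\sqrt N})$. Since $k$ is arbitrary, the lemma follows.
\end{proof}

\subsection{From Polynomial to Exponential Decay}

We finish with a doubling argument of the type used in \cite{MO}.

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Put $\delta_i=1$ for $i\le0$. With $c$ from Lemma~\ref{lem:cross}, let
\[
\bar\delta_n=\max_{0\le i\le n}\delta_ie^{-c(n-i)}.
\]
Let $N=n+n'$ with $1\le n'\le n$. Drive samples of $\phi^0_N$ and $\phi^1_N$ by revealing the annuli $A(j,j+1)$ from the outside in, down to $j=n$.

Let $j\in[n,N]$ be maximal such that the samples agree on $A(n,j)$. If $j>n$ and $\chi\le1$ on $A(n,j)$, they induce the same boundary condition on $\LA_n$. If $j<N$, there is a disagreement in $A(j,j+1)$, and for a given $j$ this has probability at most $CN^d\delta_{N-j-1}$. Lemma~\ref{lem:cross} applies conditionally on the edges outside $E_j$. When the induced boundary conditions differ, an edge at the origin disagrees with conditional probability at most $\delta_n$. Altogether,
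\[
\delta_{n+n'}\le CN^{2d}\delta_n\sum_{i=0}^{n'}\delta_{n'-i-1}e^{-ci}\le Cn^{2d+1}\delta_n\bar\delta_{n'} .
\]
Since $\bar\delta_{n'}e^{-c(n-n')}\le\bar\delta_n$ and $e^{-cn}\le\bar\delta_n$, it follows that $\bar\delta_{2n}\le Cn^{2d+1}\bar\delta_n^{\,2}$.

For a suitable $C'$, the numbers $x_n=C'n^{2d+1}\bar\delta_n$ therefore satisfy $x_{2n}\le x_n^2$. By Lemma~\ref{lem:poly}, $x_n\le\frac12$ for some $n$. Then $x_{2^in}\le2^{-2^i}$ for all $i$. As $\delta_n$ is nonincreasing, it decays exponentially.
\end{proof}

\section{Proofs of the Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:wsm}]
The cases $\beta<\beta_0$, $d=2$ and $q=2$ are known \cite{DRT,BD,DGR}; see \cite[Section 1.1]{GS}. For $d,q\ge3$ and $\beta>\beta_0$, Proposition~\ref{prop:ord} supplies the assumptions of Proposition~\ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
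The first bound follows from Theorem~\ref{thm:wsm} and Section~\ref{sec:alg}. It shows that heat bath dynamics, and hence SW, has spectral gap at least $c/(L^d\log L)$. The SW chain is reversible with nonnegative spectrum, and each configuration has stationary probability at least $e^{-CL^d}$. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Uniqueness follows from $\delta_n\to0$. D'Alimonte and Gassmann \cite{DG} prove that local probabilities and the spontaneous magnetization are analytic near any supercritical $\beta$ at which weak spatial mixing and the estimate (Pi) below both hold. The appendix establishes (Pi) for $d,q\ge3$. For $d=2$ or $q=2$ it is known; see \cite{DG}. The derivative of the free energy is determined by $m(\beta)$, so the free energy is analytic too.
\end{proof}

\appendix
\section{Coarse Graining in the Ordered Phase}

We prove Lemma~\ref{lem:good}. Let $\hat\beta$ be the slab percolation threshold, defined as in \cite{Sev}. We quote two results, valid for $d\ge3$ and all $q\ge1$.

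\begin{itemize}
\item[(Pi)] Pisztora \cite{Pis}. Let $\beta>\hat\beta$ and $\alpha>1$. For large $n$, with probability at least $1-e^{-cn}$ under any boundary condition on $\LA_{\alpha n}$, the restriction of $\omega$ to $\LA_n$ has a cluster touching all faces and no other cluster of diameter at least $n/100$.

\item[(Se)] Severo \cite[Theorem 1.3]{Sev}, building on \cite{Bod}. Suppose that for some $C\ge1$ and $a,c>0$ and infinitely many $L$, the top and bottom of $[-L,L]^{d-1}\times[-aL,aL]$ are disconnected with $\phi^0_{CL}$-probability at most $e^{-cL^{d-1}}$. Then $\beta\ge\hat\beta$.
\end{itemize}

We verify the hypothesis of (Se) at every regular $\beta>\beta_0$. Regular values are dense, so (Pi) then holds for all $\beta>\beta_0$, and Lemma~\ref{lem:good} follows. Infrared bounds were applied to slab percolation earlier in \cite{DT}. Fix a regular $\beta>\beta_0$, write $\phi=\phi^1_\beta$, and couple $\omega$ and $\sigma$ as in (P3).

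\subsection{Colored Tiles}

Let $\eps=\theta/12$. Choose $k_0$ so that the cluster of the origin has more than $k_0$ vertices with probability less than $\theta+\eps$. Call such clusters \emph{large}. Put $\tilde s_x=s_x-\one/q$ if $x$ is in a large cluster, and $\tilde s_x=0$ otherwise. Let $v_a=\theta(\be_a-\one/q)$.

The \emph{tile} $rx+[0,2r)^d$ is a union of $2^d$ cubes of side $r$. It has \emph{color} $a$ if the average of $\tilde s$ over each of them is within $\theta/2$ of $v_a$. Since $|v_a-v_{a'}|=\sqrt2\,\theta$ for $a\neq a'$, overlapping colored tiles have the same color.

\begin{lemma}\label{lem:tiles}
For every $\eps_0>0$ there is an $r$ such that any $N$ given tiles are all uncolored with probability at most $2q\eps_0^N$.
\end{lemma}

\begin{proof}
Among $N$ tiles at least $N/2^d$ are disjoint, so we may assume that the tiles are disjoint. Divide each into small cubes of side $k$, where $k$ divides $r$. A small cube is \emph{tame} if at most $(\theta+\eps)k^d$ of its vertices are in large clusters, and at least $(\theta-\eps)k^d$ are connected to each other within distance $k'$ of the cube. For large $k$, the average of $\tilde s$ over a tame cube is within $3\eps$ of some $v_a$.

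A tile is \emph{wild} if at least half of its small cubes are not tame or lie within distance $k'+k_0$ of its complement. This event depends only on the edges in the tile. Let $\eps_1>0$, and choose $k$, then $k'$, then $r$ large. By the ergodic theorem and uniqueness of the infinite cluster, a small cube is tame with probability close to $1$. By regularity and Markov's inequality, a tile is then wild with probability at most $\eps_1$ under every boundary condition. So $N$ disjoint tiles are all wild with probability at most $\eps_1^N$.

On a tile $P$, let $\Pi$ be the orthogonal projection onto functions that are constant on small cubes and sum to zero. Put $V_P=|P|^{-1}\langle\tilde s,\Pi\tilde s\rangle$. Suppose $P$ is not wild and $V_P\le2^{-d}\eps^2$. Then the average of $\tilde s$ over $P$ is within $2\eps$ of its average over some tame cube, and within $\eps$ of its average over each of the $2^d$ cubes of side $r$. So $P$ is colored.

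It remains to control $V_P$. The vector $\tilde s$ is the conditional expectation of $s-\one/q$, given $\omega$ and the colors of the large clusters. Let $f$ be supported on the tiles and sum to zero on each. By Jensen's inequality and Lemma~\ref{lem:gd},
\[
\bbE e^{\langle f,\tilde s\rangle}\le q\exp\Bigl(\frac1{2\beta}\sum_P\langle f,{\cal L}_P^{-1}f\rangle\Bigr),
\]
where ${\cal L}_P$ is the graph Laplacian of $P$. Here we used
\[
\frac1{2d}\langle f,gf\rangle=\sup_\varphi\Bigl[2\langle f,\varphi\rangle-\sum_{xy}|\varphi_x-\varphi_y|^2\Bigr]
\]
and dropped the edges that are not in a tile.

Take $f=\sqrt{2t/|P|}\,\Pi Z$ on each tile, with $Z$ standard Gaussian, and average over $Z$. The $i$th largest eigenvalue of $\Pi{\cal L}_P^{-1}\Pi$ is at most $Cr^2i^{-2/d}$, and at most $q(2r/k)^d$ eigenvalues are nonzero. Since $d\ge3$, its trace is at most $Cr^dk^{2-d}$. For $t\le cr^{d-2}$ we obtain
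\[
\bbE e^{t\sum_PV_P}\le q\exp(Ctk^{2-d}N).
\]
For large $k$ and $r$, all $N$ tiles therefore have $V_P>2^{-d}\eps^2$ with probability at most $q\eps_1^N$. A union bound over the two ways of being uncolored proves the lemma.
\end{proof}

\subsection{The Cost of Disconnection}

Let ${\cal D}$ be the event that no open path joins $\LA_L$ to $\partial\LA_{2L}$. We claim that for large $L$,
\begin{equation}\label{disc}
\phi({\cal D})\le e^{-cL^{d-1}}.
\end{equation}

Let $n=\lfloor L/r\rfloor-2$. For $z\in\{-n,\dots,n\}^{d-2}$, consider the rectangle of tiles indexed by $[-n,5n]\times[-n,n]\times\{z\}$. Its left square, with first coordinate at most $n$, consists of tiles in $\LA_L$. Its right square, with first coordinate at least $3n$, consists of tiles outside $\LA_{2L}$. In each square take the first top-to-bottom crossing of colored tiles, in some fixed order. Say that $z$ \emph{matches} if both crossings exist and have the same color.

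Suppose the rectangle contains no path of $2n+1$ uncolored tiles, diagonal steps allowed. By planar duality both crossings exist, and a left-to-right crossing of colored tiles meets both. So $z$ matches. Take $\eps_0$ small in Lemma~\ref{lem:tiles} and use a union bound over paths. With probability at least $1-e^{-cn^{d-1}}$, more than three quarters of the $z$ match.

On ${\cal D}$, the clusters meeting $\LA_L$ are finite and avoid the right squares. Adding one uniform element of $\bbZ/q\bbZ$ to all their colors preserves the law of $\sigma$ given $\omega$. So, given $\omega\in{\cal D}$, each $z$ matches with probability at most $1/2$. By Markov's inequality, more than three quarters match with conditional probability at most $2/3$. This proves \eqref{disc}.

Next we show that
\begin{equation}\label{Tsmall}
T(A(2L,4L))=o(L^{d-1}).
\end{equation}
Apply Lemma~\ref{lem:T}(ii) with $S=A(3L-w,3L+w)$ and $w$ fixed. The first term is $o(L^{d-1})$, since $\delta_n\to0$ by regularity. For the second, cover $\partial\LA_{3L}$ by $C(L/k)^{d-1}$ boxes of radius $k$. Take $w$ large in terms of $k$, and then $L$ large. By uniqueness of the infinite cluster and regularity, each box meets more than one crossing cluster of $S$ with probability at most $k^{-d}$. So the mean of $\chi$ is at most $C(L/k)^{d-1}$. As $k$ is arbitrary, \eqref{Tsmall} follows.

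Finally, let $L$ be even. Let ${\cal D}'$ be the event that no open path inside $[-2L,2L]^{d-1}\times[-L/2,L/2]$ joins its top and bottom. The intersection of $2d$ rotated translates of ${\cal D}'$ implies ${\cal D}$. By the FKG inequality, $\phi({\cal D}')\le\phi({\cal D})^{1/2d}$. The event ${\cal D}'$ is decreasing and depends only on $E_{2L}$. Lemma~\ref{lem:T}(i), \eqref{Tsmall} and \eqref{disc} therefore give
\[
\phi^0_{4L}({\cal D}')\le e^{o(L^{d-1})}\phi^1_{4L}({\cal D}')\le e^{o(L^{d-1})}\phi({\cal D}')\le e^{-cL^{d-1}}.
\]
This is the hypothesis of (Se). \qed

\end{document}
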